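\documentclass[12pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The converse of the Andreotti--Grauert theorem]
{Counterexamples to the converse of the Andreotti--Grauert theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using coarse $L^2$-estimates of $\dbar$, we show that a $q$-ample line bundle on a projective $n$-fold need not be $q$-positive for any $1\le q\le n-2$. We also disprove the Hartshorne--Schneider conjecture on submanifolds with ample normal bundle.
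\end{abstract}

\maketitle

\section{Introduction}

Andreotti and Grauert \cite{AG} proved that positive eigenvalues of a Levi form force cohomology groups to vanish or to be finite dimensional. The $L^2$-theory of $\dbar$ \cite{Hor} adds estimates to such vanishing theorems, and Deng, Ning and Wang \cite{DNW} showed that the estimates remember the positivity. It is enough to have them for all powers of a metric, with constants of subexponential growth.

This paper asks whether vanishing alone remembers the positivity. We show that it does not, in every degree where the question was left open. We begin with the notions involved.

\begin{defn}\label{def:main}
Let $L$ be a holomorphic line bundle on a projective manifold $X$ of dimension $n$, and let $0\le q\le n$.
\begin{itemize}
\item[(1)] $L$ is \emph{$q$-ample} if for every coherent sheaf $\mathcal F$ we have $H^j(X,L^m\otimes\mathcal F)=0$ for all $j>q$ and $m\gg0$.
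\item[(2)] $L$ is \emph{$q$-positive} if it has a smooth Hermitian metric whose curvature has at least $n-q$ positive eigenvalues at every point.
\item[(3)] A continuous Hermitian metric $h$ on $L$ satisfies \emph{the $L^2$-estimate of rate $a\geq 0$ above degree $q$} if the following holds for every holomorphic line bundle $F$, all $m\geq m_0(F)$ and all $j>q$. For every smooth $\dbar$-closed $(0,j)$-form $f$ with values in $L^m\otimes F$ there is a smooth $u$ with
$$\dbar u=f,\qquad \|u\|\le e^{am}\|f\|.$$
We write $\gamma_q(h)\in[0,\infty]$ for the infimum of these rates.
\end{itemize}
\end{defn}

The $L^2$-norms in (3) are formed with $h^m$ and with smooth metrics on $X$ and $F$. The number $\gamma_q(h)$ does not depend on the latter two. The condition $\gamma_q(h)=0$ is an analogue, in higher degree and without auxiliary weights, of the multiple coarse $L^2$-estimate property of \cite{HI,DNW}. For $q$-ampleness we refer to \cite{DPS96,Tot}.

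If $L$ is $q$-positive and $h$ is a metric as in (2), then:
\begin{itemize}
\item $L$ is $q$-ample, by \cite{AG};
\item $\gamma_q(h)=0$, by the Bochner--Kodaira proof of that theorem (see \S\ref{sec:line}).
\end{itemize}

Demailly, Peternell and Schneider \cite{DPS96} asked whether every $q$-ample line bundle is $q$-positive. This is trivial for $q=n$ and classical for $q=0$. Matsumura \cite{Mat13} proved it on surfaces and for semiample bundles, and Yang \cite{Yan} proved it for $q=n-1$. Ottem \cite{Ott} found counterexamples in the range $n/2-1<q<n-2$, using the failure of the Lefschetz theorem with integer coefficients. To our knowledge the cases $1\le q\le n/2-1$ and $q=n-2$ have remained open. They include the whole question on threefolds and fourfolds. Our first result settles all of them.

\begin{thm}\label{thm:positive}
For all $n$ and $q$ with $1\le q\le n-2$, there is a $q$-ample line bundle on a projective manifold of dimension $n$ which is not $q$-positive.
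\end{thm}

So, for $n\geq1$, the converse of the vanishing theorem holds exactly when $q\in\{0,n-1,n\}$. Theorem \ref{thm:positive} follows from a stronger statement, which also rules out non-smooth metrics and approximate solutions.

\begin{thm}\label{thm:rate}
For all $n$ and $q$ with $1\le q\le n-2$, there is a $q$-ample line bundle $L$ on a projective manifold of dimension $n$ such that $\gamma_q(h)>1$ for every continuous Hermitian metric $h$ on $L$.
\end{thm}

For this $L$ the equations in Definition \ref{def:main}(3) are all solvable when $m$ is large. The constants nevertheless grow exponentially, and no choice of metric brings the rate below a fixed positive number.

A complex manifold of dimension $d$ is \emph{$r$-convex} if it has a smooth exhaustion function whose Levi form has at least $d-r+1$ positive eigenvalues outside a compact set. The Hartshorne--Schneider conjecture (see \cite{Har,Sch,Dem99}) predicts that the complement of a submanifold of codimension $r$ with ample normal bundle is $r$-convex. Schneider \cite{Sch} proved this for Griffiths positive normal bundles. That covers divisors, and by \cite{Ume} it covers curves. The conjecture fails in every other dimension and codimension.

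\begin{thm}\label{thm:convex}
For all $b\ge2$ and $r\geq2$, there are a projective manifold $M$ and a submanifold $Z\subset M$ of dimension $b$ and codimension $r$, with ample normal bundle, such that $M\setminus Z$ is not $r$-convex.
\end{thm}

One obstruction is responsible for the three theorems.

\begin{defn}\label{def:seminorm}
Let $W$ be a holomorphic vector bundle and let $R\ge1$. A \emph{plurisubharmonic $R$-seminorm} on $W$ is a function $\Psi:W\to[0,\infty)$, not identically zero, such that $\log\Psi$ is plurisubharmonic on the total space and
\begin{equation}\label{eq:seminorm}
\Psi(t\xi)=|t|\,\Psi(\xi),\qquad \Psi(\xi+\eta)\le R\big(\Psi(\xi)+\Psi(\eta)\big)
\end{equation}
for all $t\in\C$ and all $\xi,\eta$ in the same fibre.
\end{defn}

Throughout, $\PP(V)$ is the bundle of \emph{lines} in a vector bundle $V$. A continuous metric $h$ on the tautological line bundle over $\PP(V)$ gives a length $|v|_h$ to each $v\in V$. It has a dual norm
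$$N_h(\xi)=\max\{|\xi(v)|: v\in V_x,\ |v|_h=1\},\qquad \xi\in V_x^* .$$
The function $N_h$ is continuous, and it satisfies the triangle inequality whether or not $|\cdot|_h$ does.

\begin{thm}\label{thm:dual}
Let $V$ be a holomorphic vector bundle of rank $q+1\geq2$ on a connected projective manifold $B$ of dimension $b\geq1$. Let $h$ be a continuous metric on the tautological line bundle over $\PP(V)$ with $\gamma=\gamma_q(h)<\infty$. Then there is a plurisubharmonic $e^{b\gamma}$-seminorm $\Psi$ on $V^*$ with
$$e^{-b\gamma}N_h\le\Psi\le N_h .$$
In particular, $\log N_h$ is plurisubharmonic if $\gamma=0$.
\end{thm}

The proof follows the plan of \cite[Theorem 1.3]{DNW}, which builds on \cite{DWZZ,HI}. One cuts off a local object where the continuous weight oscillates little, corrects it by the estimates, and takes $m$-th roots. The weights with a logarithmic pole used there are not available to us, and a Koszul complex replaces them. For optimal estimates in higher degree and their relation to Griffiths positivity, see \cite{LZ,Mat26}.

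For smooth metrics with a suitable Levi signature, the plurisubharmonicity of the dual norm is a theorem of Sommese \cite{Som}; see also \cite{Dem99}. We use his maximum principle argument for Theorem \ref{thm:convex}.

\begin{thm}\label{thm:bundle}
For every $R\ge1$ there is an ample vector bundle $E$ of rank $2$ on an abelian surface such that $E^*$ has no plurisubharmonic $R$-seminorm.
\end{thm}

The closest earlier result is the recent counterexample \cite{OA} to Griffiths' conjecture: an ample bundle of rank $2$ on $\PP^1\times\PP^1$ without a Griffiths positive Hermitian metric. We take from \cite{OA} the device of pulling back one fixed bundle by self-maps of growing degree and twisting by a fixed polarization. We claim no novelty for the failure of Griffiths' conjecture. Our applications require the exclusion of non-Hermitian norms, and of an arbitrary defect $R$ in the triangle inequality.

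\begin{rem}
Theorem \ref{thm:rate} says that, for every smooth metric, the Kodaira Laplacian has a positive eigenvalue smaller than $e^{-2m}$ in some degree $j>q$, for some fixed twist $F$ and infinitely many $m$. It does not say that there are on the order of $m^n$ such eigenvalues. We therefore do not settle Demailly's question \cite{Dem11} of whether asymptotic cohomology is the infimum of the Morse integrals.
\end{rem}

Here is the geometry behind Theorem \ref{thm:bundle}. Ampleness of $E$ provides a homogeneous plurisubharmonic function on $E^*$, with no control of its convexity. At the boundary of the ample cone such functions may be forced to vanish along a divisor, as in the example of \cite{DPS94}. We arrange that they must vanish on two different lines in a general fibre. A homogeneous plurisubharmonic function can do this, but a nonzero seminorm on $\C^2$ cannot.

\section{Plurisubharmonic seminorms in terms of $L^2$-estimates and $r$-convexity}

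\subsection{In terms of the coarse $L^2$-estimates}
This subsection proves Theorem \ref{thm:dual}. Write $\pi:X=\PP(V)\to B$ for the projection, $X_x$ for its fibres, $L$ for the tautological bundle, $K=K_{X/B}$ and $N=N_h$.

An element $\xi\in V_x^*$ is a holomorphic section of $L^{-1}$ on $X_x$, and $N(\xi)$ is its sup norm. A $(0,q)$-form $w$ with values in $K\otimes L^m$ restricts on $X_x\cong\PP^q$ to a $(q,q)$-form with values in $L^m$. So we can define
$$\sigma_w(\xi)=\int_{X_x}\xi^m\, w,\qquad \xi\in V_x^*.$$

\begin{lem}\label{lem:integral}
If $w$ is smooth and $\dbar$-closed, then $\sigma_w$ is holomorphic on $V^*$ and homogeneous of degree $m$ on the fibres. For every $\eps>0$ there is a constant $C_\eps$, independent of $m$ and $w$, such that
$$|\sigma_w|\le C_\eps\, e^{\eps m}\,\|w\|\,N^m .$$
\end{lem}

\begin{proof}
Trivialize $V$ over a chart $U$ with coordinates $z$, so that $\pi^{-1}(U)=U\times\PP^q$. Write
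$$w=w'+\sum_i d\bar z_i\wedge w_i+\cdots,$$
where $w'$ and the $w_i$ contain no $d\bar z$, and the omitted terms contain at least two. The equation $\dbar w=0$ gives $\partial w'/\partial\bar z_i=\dbar_{\PP^q}w_i$. Stokes' formula on $\PP^q$ then gives $\partial\sigma_w/\partial\bar z_i=0$. In $\xi$, the function $\sigma_w$ is a homogeneous polynomial of degree $m$.

By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|\sigma_w(\xi)|^2\le C\,N(\xi)^{2m}\int_{X_x}|w|^2,\qquad \xi\in V_x^*,
\end{equation}
with $C$ independent of $m$. Fix a finite trivializing atlas. Since $B$ is compact and $N$ is continuous, there is $\delta>0$ with the following property. Each $x\in B$ is the centre of a ball of radius $\delta$ in one of the charts, and on this ball the constant extension $\xi(y)$ of any $\xi\in V_x^*$ satisfies $N(\xi(y))\le e^\eps N(\xi)$. Apply the mean value inequality on this ball to the holomorphic function $y\mapsto\sigma_w(\xi(y))$, and use \eqref{eq:CS}.
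\end{proof}

\begin{thm}[= Theorem \ref{thm:dual}]
If $\gamma=\gamma_q(h)<\infty$, there is a plurisubharmonic $e^{b\gamma}$-seminorm $\Psi$ on $V^*$ with $e^{-b\gamma}N\le\Psi\le N$.
\end{thm}

\begin{proof}
Fix $a>\gamma$, $\eps>0$, $x_0\in B$ and $\xi_0\in V_{x_0}^*$ with $N(\xi_0)=1$. We construct, for all large $m$, a holomorphic function $\sigma_m$ on $V^*$, homogeneous of degree $m$, such that
\begin{equation}\label{eq:extension}
\sigma_m(\xi_0)=1,\qquad |\sigma_m|\le C\,e^{(ba+2\eps)m}N^m .
\end{equation}
Below, $C$ denotes constants that are independent of $m$.

\smallskip
\emph{Step 1: a local form.}
Trivialize $V$ over a neighbourhood $U$ of $x_0$, and regard $\xi_0$ as a linear form on $\C^{q+1}$. Choose $v_0\in V_{x_0}$ with $|v_0|_h=1$ and $\xi_0(v_0)=1$. The formula $\ell([v])=v/\xi_0(v)$ defines a holomorphic section of $L$ near $U\times\{[v_0]\}$, of length $1$ at $(x_0,[v_0])$. After shrinking $U$, we have $|\ell|_h\le e^\eps$ on $U\times U'$ for some neighbourhood $U'$ of $[v_0]$.

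Let $\nu$ be a smooth $(q,q)$-form on $\PP^q$ with compact support in $U'$ and integral $1$. Put $w_0=\nu\otimes\ell^m$. This is a $(0,q)$-form on $\pi^{-1}(U)$ with values in $K\otimes L^m$. It is $\dbar$-closed, because it is independent of the base variable and has top degree along the fibres. Moreover,
\begin{equation}\label{eq:local}
\int_{X_{x_0}}\xi_0^m\,w_0=1,
\end{equation}
and $|w_0|\le Ce^{\eps m}$ over each compact subset of $U$.

\smallskip
\emph{Step 2: a Koszul complex.}
Let $A$ be a very ample line bundle on $B$. Choose sections $s_1,\dots,s_b$ of $A$ whose common zero set $Y$ is finite and contains $x_0$. Put $Q=(A^{-1})^{\oplus b}$, and let $\partial_s:\Lambda^pQ\to\Lambda^{p-1}Q$ be contraction with $s=(s_1,\dots,s_b)$. We let it act on the coefficients of forms. Then $\partial_s^2=0$, and $\partial_s$ commutes with $\dbar$.

On $B\setminus Y$ choose a smooth section $s^\sharp$ of $Q$ with $s(s^\sharp)=1$, and let $\kappa$ be exterior multiplication by $s^\sharp$. Then $\partial_s\kappa+\kappa\partial_s=\mathrm{id}$.

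Choose $\chi\in C_c^\infty(U)$ equal to $1$ near $x_0$ and equal to $0$ near the other points of $Y$. Define
$$\theta_0=\chi,\qquad \theta_p=\kappa\,\dbar\theta_{p-1}\quad(1\le p\le b),\qquad\theta_{b+1}=0 .$$
For $p\geq1$, $\theta_p$ is a smooth $(0,p)$-form on $B$ with values in $\Lambda^pQ$, supported in $\supp d\chi\subset U\setminus Y$. We claim that
$$\partial_s\theta_{p+1}=\dbar\theta_p\qquad(0\le p\le b).$$
For $p=b$ both sides vanish. For $p<b$ we have $\partial_s\theta_{p+1}=\dbar\theta_p-\kappa\,\dbar\partial_s\theta_p$. The last term is zero, because $\partial_s\theta_0=0$ and, by induction, $\partial_s\theta_p=\dbar\theta_{p-1}$ for $p\geq1$.

Put $f_p=\pi^*\theta_p\wedge w_0$, extended by zero. This is a smooth $(0,q+p)$-form on $X$ with values in $\pi^*\Lambda^pQ\otimes K\otimes L^m$. Since the $\theta_p$ do not depend on $m$,
$$\dbar f_p=\partial_s f_{p+1},\qquad \|f_p\|\le Ce^{\eps m}.$$

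\smallskip
\emph{Step 3: solving the equations.}
Set $u_{b+1}=0$. For $p=b,b-1,\dots,1$ we solve successively
\begin{equation}\label{eq:descent}
\dbar u_p=f_p-\partial_s u_{p+1}.
\end{equation}
For $p=b$ the right side is closed. For $0\le p<b$ it is closed by the preceding equation:
$$\dbar(f_p-\partial_su_{p+1})=\partial_sf_{p+1}-\partial_s(f_{p+1}-\partial_su_{p+2})=0 .$$
When $p\geq1$, the right side of \eqref{eq:descent} has degree $q+p>q$, and $\pi^*\Lambda^pQ\otimes K$ is a direct sum of line bundles independent of $m$. So for large $m$ the estimate of rate $a$ gives a smooth solution with
$$\|u_p\|\le Ce^{am}\big(\|f_p\|+\|u_{p+1}\|\big).$$
After $b$ steps we obtain a $\dbar$-closed form
$$w=f_0-\partial_su_1,\qquad \|w\|\le Ce^{(ba+\eps)m}.$$
Since $s(x_0)=0$ and $\chi(x_0)=1$, the forms $w$ and $w_0$ agree on $X_{x_0}$. By \eqref{eq:local} and Lemma \ref{lem:integral}, $\sigma_m=\sigma_w$ satisfies \eqref{eq:extension}.

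\smallskip
\emph{Step 4: taking roots.}
Consider all pairs $(m,\sigma)$, where $m\geq1$ and $\sigma$ is a holomorphic function on $V^*$, homogeneous of degree $m$, with $|\sigma|\le N^m$. Let $\Psi$ be the upper semicontinuous regularization of $\sup|\sigma|^{1/m}$. Then $\log\Psi$ is plurisubharmonic and $\Psi(t\xi)=|t|\Psi(\xi)$. As $N$ is continuous, $\Psi\le N$. By \eqref{eq:extension},
$$\Psi(\xi_0)\ge C^{-1/m}e^{-ba-2\eps}$$
for all large $m$. Let $m\to\infty$, and then $\eps\to0$ and $a\to\gamma$. Since $\xi_0$ was arbitrary, $\Psi\ge e^{-b\gamma}N$. Finally,
$$\Psi(\xi+\eta)\le N(\xi)+N(\eta)\le e^{b\gamma}\big(\Psi(\xi)+\Psi(\eta)\big).\qedhere$$
\end{proof}

\subsection{In terms of $r$-convexity}
The next lemma adapts the argument of Sommese \cite{Som} to exhaustion functions that need not be homogeneous.

\begin{lem}\label{lem:sommese}
Let $V$ be a holomorphic vector bundle of rank $r$ on a compact complex manifold $B$. Let $M=\PP(V\oplus\OO)$ be its projective completion and $Z\subset V\subset M$ the zero section. If $M\setminus Z$ is $r$-convex, then $V^*$ has a plurisubharmonic $1$-seminorm which is positive outside the zero section.
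\end{lem}

\begin{proof}
Let $b=\dim B$. Let $\rho$ be an exhaustion of $M\setminus Z$ whose Levi form has at least $b+1$ positive eigenvalues outside a compact set. Choose $c$ larger than the maximum of $\rho$ on this set and on $M\setminus V$. Then $P=Z\cup\{\rho\ge c\}$ is a compact neighbourhood of $Z$ in $V$. Define
$$\Psi(\xi)=\max\{|\xi(v)|:v\in P\cap V_x\},\qquad \xi\in V_x^*.$$
This is a norm on each fibre, and it is upper semicontinuous since $P$ is compact.

Trivialize $V$ over a chart and consider an affine line $t\mapsto(x(t),\xi(t))$. We show that $\log\Psi$ is subharmonic on it. If $x(t)$ is constant, this holds because the logarithm of a norm is plurisubharmonic. So assume $x'(t)\ne0$.

If subharmonicity fails, there are a closed disc $D$ and a polynomial $g$ such that $\log\Psi(\xi(t))\le\operatorname{Re}g(t)$ on $\partial D$ but not on all of $D$. Replace $\xi$ by $e^{-g}\xi$. Then $\Psi(\xi(t))$ attains its maximum $\mu>1$ over $D$ at an interior point $t_0$. Choose $v_0\in P\cap V_{x(t_0)}$ with $|\xi(t_0)(v_0)|=\mu$, and put
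$$\Sigma=\{v\in V_{x(t)}:\ t\in D^\circ,\ \xi(t)(v)=\xi(t_0)(v_0)\}.$$
This is a locally closed complex submanifold of $V\setminus Z$ of dimension $r$.

If $\rho(v)>c$ at some $v\in\Sigma\cap V_{x(t)}$, then $P$ contains $(1+\eps)v$ for small $\eps>0$. This gives $\Psi(\xi(t))>\mu$, which is impossible. So $\rho\le c$ on $\Sigma$, while $\rho(v_0)\ge c$. Hence the Levi form of $\rho$ at $v_0$ is seminegative on the $r$-dimensional space $T_{v_0}\Sigma$. But it is positive definite on a subspace of dimension $b+1$, and $\dim M=b+r$. This is a contradiction.
\end{proof}

\section{Ample vector bundles without plurisubharmonic seminorms}

We now prove Theorem \ref{thm:bundle}, starting from a bundle that is only nef. We use the standard facts that pull-backs of nef bundles are nef, and that a nef bundle twisted by an ample line bundle is ample \cite[\S6.2]{Laz}.

Let $C$ be an elliptic curve and $\tau\in C$ a point of order $2$. Let $A$ be the pull-back to $C$ of a line bundle $A'$ of degree $4$ on $C'=C/\{0,\tau\}$, so that $\deg A=8$. The translation by $\tau$ lifts to a linear involution $g_0$ of the total space of $A^{-1}$. Put $g=2g_0$. Then
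\begin{equation}\label{eq:holonomy}
g^2=4\cdot\mathrm{id}.
\end{equation}
On $S=C\times C$, with points $(x,y)$, consider the line bundles $F_i=\mathrm{pr}_i^*A$ and the disjoint curves
$$\Gamma_0=\{y=x\},\qquad\Gamma_1=\{y=x+\tau\}.$$
Put $\Gamma=\Gamma_0+\Gamma_1$. Let $\varphi:F_1^{-1}|_\Gamma\to F_2^{-1}|_\Gamma$ be the isomorphism given by the identity on $\Gamma_0$ and by $g$ on $\Gamma_1$.

Define $G\subset F_1\oplus F_2$ to be the sheaf of pairs $(s_1,s_2)$ such that
$$\langle\alpha,s_1\rangle=\langle\varphi(\alpha),s_2\rangle\qquad\text{for all }\alpha\in F_1^{-1}|_\Gamma .$$
Near a point of $\Gamma=\{t=0\}$, choose frames in which $\varphi=1$. Then $G$ has the basis $(1,1)$, $(t,0)$. So $G$ is a vector bundle of rank $2$, and the projections $G\to F_1$ and $G\to F_2$ are surjective. Their kernels are
$$K_1=F_2(-\Gamma),\qquad K_2=F_1(-\Gamma).$$
The dual maps $\iota_i:F_i^{-1}\to G^*$ are embeddings of vector bundles. Their images span $G^*$ outside $\Gamma$, and
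\begin{equation}\label{eq:glue}
\iota_1=\iota_2\circ\varphi\qquad\text{over }\Gamma .
\end{equation}
Let $p:T=\PP(G^*)\to S$ be the projection and $\OO_T(1)$ the dual of the tautological bundle. Let $D_i\subset T$ be the section defined by $\iota_i$.

\begin{lem}\label{lem:nef}
The bundle $G$ is nef; that is, $\OO_T(1)$ is nef.
\end{lem}

\begin{proof}
The inclusion $K_i\subset G$ gives a section of $\OO_T(1)\otimes p^*K_i^{-1}$ with divisor $D_i$. Therefore
$$\OO_T(2)\cong\OO_T(D_1+D_2)\otimes p^*\big(F_1\otimes F_2(-2\Gamma)\big).$$
Let $\mathfrak f_i$ be a fibre of $\mathrm{pr}_i$ and $\Delta^-=\{y=-x\}$. The identity $|x-y|^2+|x+y|^2=2|x|^2+2|y|^2$, applied to the translation invariant representatives, gives $\Gamma_0+\Delta^-\equiv2\mathfrak f_1+2\mathfrak f_2$. Hence
$$F_1+F_2-2\Gamma\equiv8\mathfrak f_1+8\mathfrak f_2-4\Gamma_0\equiv4\Delta^-,$$
which is nef. So $\OO_T(1)$ has nonnegative degree on every irreducible curve not contained in $D_1\cup D_2$. On $D_i\cong S$ it restricts to the nef bundle $F_i$.
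\end{proof}

\begin{lem}\label{lem:vanish}
Let $\Psi:G^*\to[0,\infty)$ satisfy $\Psi(t\xi)=|t|\Psi(\xi)$, and suppose that $\log\Psi$ is plurisubharmonic outside the zero section. Then $\Psi$ vanishes on the images of $\iota_1$ and $\iota_2$.
\end{lem}

\begin{proof}
A nonzero $\alpha\in A_x^{-1}$ defines a constant section of $F_1^{-1}$ along $\{x\}\times C$. Its image under $\iota_1$ is a compact holomorphic curve in $G^*$ that avoids the zero section. By the maximum principle, $\Psi$ is equal on this curve to a constant $n_1(\alpha)\in[0,\infty)$. Define $n_2$ on $A^{-1}$ in the same way, using $\iota_2$ and the curves $C\times\{y\}$.

By \eqref{eq:glue} over $\Gamma_0$ we have $n_1=n_2$. Over $\Gamma_1$ we get $n_1=n_2\circ g$. With \eqref{eq:holonomy} this gives $n_1=n_1\circ g^2=4n_1$. Thus $n_1=n_2=0$.
\end{proof}

Fix an ample line bundle $H$ on $S$. Give $H^{-1}$ a smooth metric such that $dd^c\log|e|=\omega$ for every local holomorphic frame $e$, where $\omega$ is a translation invariant K\"ahler form. Let $[k]:S\to S$ be multiplication by $k\geq1$. By Lemma \ref{lem:nef}, the bundle
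$$E_k=[k]^*G\otimes H$$
is ample.

\begin{thm}[= Theorem \ref{thm:bundle}]
Let $R\ge1$. For all sufficiently large $k$, the bundle $E_k^*$ has no plurisubharmonic $R$-seminorm.
\end{thm}

\begin{proof}
Suppose that $E_k^*$ has a plurisubharmonic $R$-seminorm $\Phi_k$ for infinitely many $k$. We first transfer these to $G^*$. For $z\in S$ and $\xi\in G_z^*$ put
$$\Psi_k(\xi)=\max_{z'\in[k]^{-1}(z)}\Phi_k(\xi\otimes e_{z'}),$$
where $e_{z'}$ is a unit vector in $H^{-1}_{z'}$. Then $\Psi_k$ is not identically zero and satisfies \eqref{eq:seminorm}. The map $[k]$ is an unramified covering with $[k]^*\omega=k^2\omega$. So, locally over $S$, $\log\Psi_k$ is the maximum of finitely many functions that become plurisubharmonic after adding a potential of $k^{-2}\omega$. The same is therefore true of $\log\Psi_k$.

Fix a smooth Hermitian metric on $G^*$. Let $\theta$ be the smooth form on $T$ whose pull-back to the complement of the zero section of $G^*$ is $dd^c\log|\xi|$. The function
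$$u_k([\xi])=\log\frac{\Psi_k(\xi)}{|\xi|}$$
is quasi-plurisubharmonic on $T$, with $\theta+k^{-2}p^*\omega+dd^cu_k\ge0$. Multiply $\Psi_k$ by a constant so that $\max_Tu_k=0$.

We use two standard facts about such normalized families \cite[Chapters 1 and 8]{GZ}. First, a subsequence converges in $L^1(T)$ to a quasi-plurisubharmonic function $u$, and here $\theta+dd^cu\ge0$. Second, by Hartogs' lemma, $\limsup_k\max_Du_k\le\max_Du$ along this subsequence for every compact $D\subset T$.

Lemma \ref{lem:vanish} applies to $\Psi(\xi)=e^{u([\xi])}|\xi|$, and shows that $u=-\infty$ on $D_1\cup D_2$. Consequently,
$$\eps_k:=\max_{D_1\cup D_2}e^{u_k}\longrightarrow0 .$$
Let $U$ be a ball relatively compact in $S\setminus\Gamma$. There is a constant $C_U$ such that every unit vector $\xi\in G^*|_U$ is a sum $\xi_1+\xi_2$, with $\xi_i$ in the image of $\iota_i$ and $|\xi_i|\le C_U$. By \eqref{eq:seminorm},
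$$\Psi_k(\xi)\le2RC_U\,\eps_k .$$
So $u_k\to-\infty$ uniformly on the open set $p^{-1}(U)$. This contradicts the convergence in $L^1(T)$.
\end{proof}

\section{Failure of $q$-positivity and of $r$-convexity}

Given $b\geq2$, $r\ge2$ and $R\geq1$, let $E=E_k$ be as in Theorem \ref{thm:bundle}. Put
\begin{equation}\label{eq:V}
B=S\times\PP^{b-2},\qquad V=\big(E\oplus H^{\oplus(r-2)}\big)\boxtimes\OO(1).
\end{equation}
Then $V$ is an ample bundle of rank $r$ on a projective manifold of dimension $b$. The restriction of $V^*$ to $S\times\{\mathrm{pt}\}$ contains $E^*$ as a direct summand. By restriction we conclude:
\begin{equation}\label{eq:none}
\text{$V^*$ has no plurisubharmonic $R$-seminorm that is positive off the zero section.}
\end{equation}

\subsection{The question of Demailly, Peternell and Schneider}\label{sec:line}

\begin{thm}[= Theorems \ref{thm:positive} and \ref{thm:rate}]
Let $1\le q\le n-2$. Define $V$ by \eqref{eq:V} with $b=n-q$, $r=q+1$ and $R=e^b$. Then the tautological line bundle $L$ on the $n$-fold $X=\PP(V)$ is $q$-ample, and $\gamma_q(h)>1$ for every continuous metric $h$ on $L$. In particular, $L$ is not $q$-positive.
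\end{thm}

\begin{proof}
Every coherent sheaf on $X$ is a quotient of a finite direct sum of line bundles. By descending induction on $j$, it is therefore enough to check Definition \ref{def:main}(1) for line bundles. Each of these has the form $L^l\otimes\pi^*F$, with $l\in\mathbb Z$ and $F$ a line bundle on $B$. For $m\ge r$, relative duality gives
$$R^q\pi_*L^m\cong\Sym^{m-r}V\otimes\det V,\qquad R^i\pi_*L^m=0\quad(i\ne q).$$
Hence
$$H^j(X,L^m\otimes\pi^*F)\cong H^{j-q}(B,\Sym^{m-r}V\otimes\det V\otimes F).$$
Since $V$ is ample, this vanishes for $j>q$ and $m\gg0$. So $L$ is $q$-ample.

If $\gamma_q(h)\le1$, Theorem \ref{thm:dual} gives a plurisubharmonic $e^b$-seminorm $\Psi\ge e^{-b}N_h$ on $V^*$. This contradicts \eqref{eq:none}.

Finally, suppose that $h$ is smooth and that its curvature has at least $n-q$ positive eigenvalues everywhere. The Bochner--Kodaira proof of the Andreotti--Grauert theorem \cite[Chapter VII, \S5]{Dem} provides a Hermitian metric on $X$ with the following property. For every $F$ and all large $m$,
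$$\|v\|^2\le\|\dbar v\|^2+\|\dbar^*v\|^2$$
for all smooth $(0,j)$-forms $v$ with values in $L^m\otimes F$ and $j>q$. Thus the Laplacian satisfies $\Box\geq1$ in these degrees. For $\dbar$-closed $f$, the smooth form $u=\dbar^*\Box^{-1}f$ solves $\dbar u=f$ with $\|u\|\le\|f\|$. So $\gamma_q(h)=0$, which we have just excluded.
\end{proof}

\begin{rem}
The obstruction is not topological. Replacing $g=2g_0$ by $\lambda g_0$ gives a smooth family $(X_\lambda,L_\lambda)$ over $\lambda\in\C^*$, and every $L_\lambda$ is $q$-ample by the same proof. For $\lambda=1$, the bundle $G$ is pulled back from the bundle on $C'\times C'$ of pairs that agree on the diagonal. Since $A'$ is very ample, that bundle is generated by the sections $(s(x),s(y))$ with $s\in H^0(C',A')$. Then $V$ is Griffiths positive, and $L_1$ is $q$-positive.
\end{rem}

\subsection{The Hartshorne--Schneider conjecture}

\begin{thm}[= Theorem \ref{thm:convex}]
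Let $b,r\geq2$, and define $V$ by \eqref{eq:V} with any $R\geq1$. The zero section $Z$ of $V$ has ample normal bundle in $M=\PP(V\oplus\OO)$, and $M\setminus Z$ is not $r$-convex.
\end{thm}

\begin{proof}
The normal bundle of $Z$ is $V$, which is ample. If $M\setminus Z$ were $r$-convex, Lemma \ref{lem:sommese} would contradict \eqref{eq:none}.
\end{proof}

\begin{rem}
This gives a second proof of Theorem \ref{thm:positive}, though not of Theorem \ref{thm:rate}. The manifold $M\setminus Z$ is the total space of $L^{-1}$. If $h$ were a metric making $L$ $(r-1)$-positive, then $|v|_h^{-2}$ would be an exhaustion of $M\setminus Z$ whose Levi form has at least $b+1$ positive eigenvalues on $V\setminus Z$.
\end{rem}

\end{document}
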